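\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\UU{\mathbb U}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\nn{\mathbf n}
\newcommand\ttt{\mathbf t}
\newcommand\GG{\mathcal G}
\newcommand\cA{\mathcal A}
\newcommand\cK{\mathcal K}
\newcommand\pp{\mathfrak p}
\newcommand\eps{\varepsilon}

\title[Dimers at an Arbitrary Free Boundary]{Gibbs Measures and Local Statistics of Dimers at an Arbitrary Free Boundary}
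\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study dimers on a general periodic bipartite planar graph near a boundary on which monomers are allowed. The boundary may have any direction, rational or not, any bounded roughness, and any monomer weights bounded away from $0$ and $\infty$.

We classify the half-plane Gibbs measures that have a liquid asymptotic slope, without assuming translation invariance. Such a measure exists exactly when the slope satisfies the Neumann condition for the surface tension. It is unique for all but countably many slopes. It is unique for every slope if the boundary is periodic, and almost surely for each slope if the boundary is stationary.

We then show that these measures are the local limits at liquid points of the free boundary of an arbitrary domain, also for slowly varying weights. This applies to domino tilings with boundary monomers and to doubly free-boundary rail-yard dimers. The main step is to show that, when two samples of different slopes are superimposed, all infinite paths start on the boundary and point the same way.
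\end{abstract}

\maketitle

\section{Introduction}

\subsection{Free boundaries and exact solvability}

A dimer model has a free boundary when some of its boundary vertices may stay unmatched. The height function is not prescribed there, and the model chooses its own boundary values. Li \cite{Li} studies this situation for the rail-yard graphs of \cite{BBCCR}, with both ends free, and obtains limit shapes and Gaussian fluctuations from contour formulas. These formulas rest on the reflection identities of the free boundary Schur process \cite{BBNV}. They require a particular family of graphs, weights and domains.

We ask what a dimer configuration looks like at a free boundary in general. In the bulk, the corresponding theory has two parts. Sheffield \cite{She} classified the ergodic Gibbs measures by their slopes, and Kenyon, Okounkov and Sheffield \cite{KOS} computed them. Cohn, Kenyon and Propp \cite{CKP} conjectured that these measures are the local limits in arbitrary domains, and Aggarwal \cite{Agg} proved this for lozenge tilings. See also \cite{Las} for bounded perturbations of the boundary heights, and \cite{Hu} for recent work on global fluctuations.

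At a free boundary, the literature known to us contains neither part. It consists of exact computations in particular geometries. Betea, Bouttier, Nejjar and Vuleti\'c \cite{BBNV} found Pfaffian local limits for symmetric plane partitions and plane overpartitions. Giuliani, Jauslin and Lieb \cite{GJL} gave a Pfaffian formula for boundary monomers. Berestycki, Lis and Qian \cite{BLQ} used it to construct a half-plane measure on the square lattice, as a limit of specially shaped domains, and proved that its scaling limit is the Neumann free field. Other results on lozenge tilings with a free side are in \cite{CK,DR,Pan}.

\subsection{Classification and local statistics}

We prove both parts for general periodic bipartite planar graphs. Let $\sigma$ be the surface tension and $\nn$ the normal to the boundary. Theorem~\ref{t:class} says that a half-plane Gibbs measure of liquid slope $\rho$ exists if and only if
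\[
\nn\cdot\nabla\sigma(\rho)=0 .
\]
These slopes form a curve. Along it, the density of monomers at each single boundary site is monotone, whichever Gibbs measures are chosen. The measure is unique outside a countable set of slopes. For a periodic boundary it is always unique. For a stationary boundary, such as an irrational line with random intercept or a line with independent random monomer weights, it is almost surely unique at each slope.

Theorem~\ref{t:local} says that these measures are the local limits in arbitrary domains. Thus, at a liquid point of a periodic free boundary, the rest of the domain influences the local statistics through one number, the tangential slope of the limit shape.

The results have three limitations. We do not know whether the countable exceptional set is always empty. We exclude slopes that are lattice points or lie on the boundary of the Newton polygon. Finally, we characterize the limit measure but give no formula for it.

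\subsection{One-way paths}

Superimpose independent samples from Gibbs measures with two nearby slopes. As in Sheffield's cluster swapping \cite{She}, the two samples can be exchanged along finite paths, so only infinite paths distinguish the measures. We show that every infinite path starts on the boundary and that they all have the same orientation. The probability that one starts at a given site is therefore a difference of two monomer densities. The sum of these differences along the boundary is governed by the difference of the slopes, which can be made small. Monotonicity in the slope thus takes the place of translation invariance.

This monotonicity is an infinite-volume relative of the negative dependence of monomers \cite{HL,BBL}. The local modifications in our proof are in the spirit of Burton and Keane \cite{BK}.

The argument needs a local law, stating that flatness of the height function persists down to bounded scales. Aggarwal \cite{Agg} introduced such a law for lozenge tilings in the bulk, using the regularity theory of De Silva and Savin \cite{DS}. We prove a version that holds up to a free boundary. It uses the four functions theorem and the compactness method for improvement of flatness \cite{AL,Sav}. Apart from the properties of $\sigma$ quoted from \cite{KOS}, determinants enter in only one estimate.

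\subsection{Organization of the paper}

Section~\ref{s:bk} defines the model and states the results. Section~\ref{s:pf} shows that the height function is an approximate minimizer of the surface tension. Section~\ref{s:ll} deduces the local law. Section~\ref{s:paths} studies the infinite paths. Section~\ref{s:main} proves the main theorems, and Section~\ref{s:ex} gives examples. Appendix~\ref{s:app} collects technical lemmas.

\section{Background}\label{s:bk}

\subsection{Periodic graphs and height functions}

Let $G$ be a connected, locally finite, bipartite plane graph with bounded faces. We assume that $G$ and its colouring are invariant under $\ZZ^2$, and we fix periodic edge weights $\nu(e)>0$. We mark a point in each face, periodically, and identify faces with their marked points.

Fix a periodic perfect matching $M_0$. The height function $h$ of a perfect matching $M$ is the integer function on faces, defined up to a constant, such that
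\begin{equation}\label{e:h}
h(f')-h(f)=\mathbf 1_M(e)-\mathbf 1_{M_0}(e)
\end{equation}
when the dual edge from $f$ to $f'$ crosses $e$ with its white end on the left. Conversely, every integer function whose increments take the values allowed by \eqref{e:h} comes from a matching. Hence the minimum and maximum of two height functions are height functions. The Newton polygon $\mathcal N$ is the convex hull of the slopes of the $\ZZ^2$-periodic matchings.

\begin{assumption}\label{a:G}
Every edge of $G$ lies in a $\ZZ^2$-periodic perfect matching, and $\mathcal N$ has nonempty interior.
\end{assumption}

This nondegeneracy is assumed throughout. The surface tension $\sigma(\rho)$ is minus the free energy per fundamental domain of the matchings of a large torus with slope $\rho$. Let $F(b)=\max_\rho\,(b\cdot\rho-\sigma(\rho))$. We use the following facts from \cite[Sections 3 and 5]{KOS}.
\begin{enumerate}
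\item[(K1)] Let $\Delta(M)\in\ZZ^2$ be the height change of a matching of $G/n\ZZ^2$. Then
\[
F(b)=\lim_{n\to\infty}n^{-2}\log\sum_M\nu(M)e^{n\,b\cdot\Delta(M)} .
\]
Moreover $F(b)$ is the mean of $\log|P(e^{b_1}z,e^{b_2}w)|$ over $|z|=|w|=1$, where $P$ is the suitably normalized characteristic polynomial.
\item[(K2)] The function $\sigma$ is strictly convex in the interior of $\mathcal N$. On $\operatorname{int}\mathcal N\setminus\ZZ^2$ it is smooth, with $\det D^2\sigma=\pi^2$.
\end{enumerate}
We call the slopes in $\operatorname{int}\mathcal N\setminus\ZZ^2$ \emph{liquid}.

\subsection{Free boundaries}

Fix a constant $\Lambda\ge1$.

\begin{definition}
A \emph{free boundary} is a simple bi-infinite dual path $\Gamma=(f_j)_{j\in\ZZ}$ such that $|i-j|\le\Lambda(1+|f_i-f_j|)$ for all $i,j$. Let $e_j$ be the edge that it crosses between $f_j$ and $f_{j+1}$.

A \emph{free region} $H$ consists of the vertices on one side of $\Gamma$, all edges incident to them, and the faces on that side or on $\Gamma$. Its edges carry weights in $[\Lambda^{-1},\Lambda]$. A \emph{cover} of $H$ is a set of edges of $H$ that covers each vertex of $H$ exactly once.
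\end{definition}

The boundary edge $e_j$ has one endpoint in $H$. Its presence in a cover represents a monomer at that endpoint. Formula \eqref{e:h} identifies covers with height functions on the faces of $H$, modulo constants.

Height functions on $H$ are uniformly Lipschitz. Indeed, join two faces by a short dual path in $G$, and replace the part between its first and last visits to $\Gamma$ by a segment of $\Gamma$. We extend them to $\RR^2$ with the same Lipschitz constant.

A measure on covers is \emph{Gibbs} in a region if, given all edges outside any finite set in that region, the conditional probability of a cover is proportional to the product of its weights on that set. In particular, given the heights outside a finite set of faces, the heights on the set are distributed proportionally to their weight. The set may contain faces of $\Gamma$.

We say that $h$ is \emph{$\eps$-flat with slope $\rho$} on the ball $B(x,r)$ if the oscillation of $h(f)-\rho\cdot f$ over the faces of $H$ in the ball is at most $\eps r$.

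Fix an orthonormal basis $(\ttt,\nn)$ of $\RR^2$, which need not be related to the lattice. We call $\ttt$ the direction to the right.

\begin{definition}
A \emph{free half-plane} is a free region $H$ such that $\Gamma$ lies in the strip $|x\cdot\nn|\le\Lambda$, the region lies on the side $x\cdot\nn\to+\infty$, and the weights equal $\nu$ outside the strip. We index $\Gamma$ from left to right, with $f_0$ nearest to the origin.

A Gibbs measure $\mu$ on $H$ \emph{has slope $\rho$} if, for every $\eps>0$, the probability that $h$ is $\eps$-flat with slope $\rho$ on $B(0,r)$ tends to $1$ as $r\to\infty$. Let $\GG_H(\rho)$ be the set of these measures, and put
\[
p_j(\mu)=\EE_\mu\bigl[h(f_{j+1})-h(f_j)\bigr].
\]
\end{definition}

Up to a sign and a constant, $p_j(\mu)$ is the probability of $e_j$.

\subsection{Main Results}

Call a liquid slope $\rho$ \emph{Neumann} if $\nn\cdot\nabla\sigma(\rho)=0$. By (K2) and the implicit function theorem, the Neumann slopes form a smooth curve $\rho(s)$, where the parameter $s=\rho\cdot\ttt$ ranges over an open set $S\subset\RR$.

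\begin{theorem}[Classification]\label{t:class}
Let $H$ be a free half-plane.
\begin{enumerate}
\item For a liquid slope $\rho$, the set $\GG_H(\rho)$ is nonempty if and only if $\rho$ is Neumann.
\item Let $s<s'$ lie in the same component of $S$. Then $p_j(\mu)\le p_j(\mu')$ for all $j$, all $\mu\in\GG_H(\rho(s))$ and all $\mu'\in\GG_H(\rho(s'))$.
\item For all but countably many $s\in S$, the set $\GG_H(\rho(s))$ has exactly one element.
\item If $H$, with its weights, is invariant under a nonzero lattice translation, then $\GG_H(\rho(s))$ has exactly one element for every $s\in S$.
\item Suppose that $H$ is random, and that the sequence of pictures of $H$ seen from the faces $f_j$, modulo lattice translations, is stationary. Then for each $s\in S$, almost surely $\GG_H(\rho(s))$ has exactly one element.
\end{enumerate}
\end{theorem}

For the second theorem we place the boundary point of interest at the origin.

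\begin{assumption}\label{a:dom}
Let $\alpha\in(0,1]$ and let $\rho$ be liquid. For each $N$, let $\PP_N$ be a dimer measure on a weighted graph that coincides in $B(0,N)$ with a free region $H_N$, and let $\PP_N$ be Gibbs in that ball. Put $\omega_N(x)=\Lambda+\Lambda|x|^{1+\alpha}N^{-\alpha}$.
\begin{enumerate}
\item In $B(0,N)$, the region $H_N$ contains all faces with $x\cdot\nn>\omega_N(x)$ and none with $x\cdot\nn<-\omega_N(x)$. Its boundary lies between these two curves.
\item The weight of an edge $e$ located at $x\in B(0,N)$ with $x\cdot\nn>\omega_N(x)$ is $\nu(e)e^{\xi}$, where $|\xi|\le\Lambda((1+|x|)/N)^\alpha$.
\item For every $\eps>0$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\PP_N\bigl(h\text{ is not $\eps$-flat with slope $\rho$ on }B(0,\delta N)\bigr)=0 .
\]
\end{enumerate}
\end{assumption}

Nothing is assumed outside $B(0,N)$. Conditions (1) and (2) allow $C^{1,\alpha}$ boundary arcs and H\"older varying weights. Condition (3) says that the origin is a liquid point. It holds if $N^{-1}h(N\,\cdot)$ converges uniformly in probability to a limit shape that is differentiable at $0$ with gradient $\rho$.

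\begin{theorem}[Universality of local statistics]\label{t:local}
Suppose Assumption~\ref{a:dom} holds. Then $\rho$ is Neumann, and every subsequential local limit of $(H_N,\PP_N)$ is a free half-plane $H$ together with a measure in $\GG_H(\rho)$.

In particular, suppose that $H_N\to H$ locally and that $\GG_H(\rho)$ has one element, as it does whenever $H$ is periodic. Then $\PP_N$ converges locally to that element.
\end{theorem}

\section{Partition Function Estimates}\label{s:pf}

In Sections~\ref{s:pf}--\ref{s:paths} we fix a liquid slope $\rho_*$. The positive constants $C,c,\gamma$ may change from line to line. They depend only on $G,\nu,\Lambda,\alpha,\nn$ and $\rho_*$, and $\gamma\le1$.

\subsection{Rounding}

\begin{lemma}\label{l:round}
There are $c_0>0$ and a monotone map $\varphi\mapsto[\varphi]$ with the following property. If $\varphi(x)-\rho_*\cdot x$ is $2c_0$-Lipschitz on a region, then $[\varphi]$ is a height function there and $|[\varphi]-\varphi|\le C$.
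\end{lemma}

\begin{proof}
Write $\rho_*$ as a convex combination of the slopes of all periodic matchings, with positive coefficients. Let $h_*$ be the same combination of their height functions. Every edge has positive frequency in this combination. No edge has frequency $1$, since $G$ is connected. So each increment of $h_*$ lies strictly between the two consecutive integers allowed by \eqref{e:h}. For small $c_0$ the same is true of $h_*(f)+\varphi(f)-\rho_*\cdot f$. Define $[\varphi](f)$ as the integer part of this quantity.
\end{proof}

Let $U$ be a closed ball of liquid slopes centred at $\rho_*$, of radius at most $c_0/1000$. We write $\frac12U$ and $\frac14U$ for the concentric balls of half and a quarter of the radius.

\subsection{Cells}

A \emph{cell} of side $\ell$ is a square $Q=z+[0,\ell)^2$ with $z\in\ell\ZZ^2$. Write $\langle\nabla\varphi\rangle_Q$ for the mean of $\nabla\varphi$ over $Q$. This is a boundary integral, so it changes by $O(t/\ell)$ when $\varphi$ changes by at most $t$.

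Consider a matching that covers all vertices within a large fixed distance of $Q$. Its \emph{pattern} $\eta$ on $Q$ is the set of its dimers whose white end is in $Q$. The pattern determines $\langle\nabla h\rangle_Q$ up to $O(1/\ell)$, and we fix one such value $s(\eta)$.

\begin{lemma}\label{l:cell}
Uniformly for $b$ in compact sets and $\ell\ge2$, the sum $Z_\ell(b)=\sum_\eta\nu(\eta)e^{\ell^2b\cdot s(\eta)}$ satisfies
\[
\log Z_\ell(b)=\ell^2F(b)+O(\ell\log\ell).
\]
\end{lemma}

\begin{proof}
A matching $M$ of the torus of side $n=k\ell$ is determined by its $k^2$ patterns, and $n\Delta(M)=\sum\ell^2s(\eta)+O(k^2\ell)$. So the sum in (K1) is at most $(e^{C\ell}Z_\ell(b))^{k^2}$. Letting $k\to\infty$ gives the lower bound.

For the upper bound, use the periodic weights $\nu_b$ with magnetic field $b$ \cite[Section 2.3]{KOS}. They satisfy $\nu_b(\eta)=\nu(\eta)e^{\ell^2b\cdot s(\eta)+O(\ell)}$, and their characteristic polynomial is $P_b(z,w)=P(e^{b_1}z,e^{b_2}w)$.

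Fix the dimers that have exactly one end in $Q$. There are at most $e^{C\ell}$ choices. The other dimers form a perfect matching of a subgraph of $Q$. One such matching extends to a neighbourhood of $Q$, so every cycle alternating for it encloses an even number of vertices. By Kasteleyn's theorem, the total weight of these matchings is $|\det X|$, where $X$ is a square submatrix of the Kasteleyn matrix.

Regard $X$ as a submatrix of the Kasteleyn matrix $K$ of a torus of side $\ell'=\ell+C$, twisted by arbitrary phases along two seams that avoid $Q$. Let $I$ be the set of columns of $X$. It omits at most $C\ell$ columns of $K$. For $0<\tau<1$ put $A=K^*K+\tau^2$. Then $X^*X\le A_{II}$, and the Schur complement of $A_{II}$ in $A$ is at least $\tau^2$. Hence
\[
\log|\det X|\le C\ell\log(1/\tau)+\tfrac12\log\det A .
\]
The Fourier transform writes $\det A$ as a product of $\ell'^2$ factors, each at most $|P_b(z,w)|^2+C\tau^2$. Averaging over the two phases makes each point $(z,w)$ uniform on the unit torus. Also
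\[
\tfrac12\log(|P_b|^2+C\tau^2)\le\log|P_b|+C\tau^\gamma|P_b|^{-\gamma}.
\]
By (K1) and Lemma~\ref{l:poly}, we get $\log|\det X|\le C\ell\log(1/\tau)+\ell'^2(F(b)+C\tau^\gamma)$. Take $\tau=\ell^{-1/\gamma}$.
\end{proof}

\begin{lemma}\label{l:ld}
There is $c_1>0$ such that the following hold for $\rho\in U$ and $b=\nabla\sigma(\rho)$.
\begin{enumerate}
\item For each $s\in\RR^2$, the total weight of the patterns with $|s(\eta)-s|\le1/\ell$ is at most
\[
\exp\Bigl(-\ell^2\bigl[\sigma(\rho)+b\cdot(s-\rho)+2c_1|s-\rho|^2\bigr]+C\ell\log\ell\Bigr).
\]
\item Let $\ell=m^2$ be large. The total weight of the patterns whose height function is within $C\ell^{1-\gamma}$ of an affine function of slope $\rho$ is at least $\exp(-\ell^2\sigma(\rho)-C\ell^{2-\gamma})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $s$ is bounded. By (K2), for small $\xi$,
\[
F(b+\xi)\le b\cdot\rho-\sigma(\rho)+\xi\cdot\rho+C|\xi|^2 .
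\]
Apply Lemma~\ref{l:cell} at $b+\xi$, with $\xi$ a small fixed multiple of $s-\rho$.

(2) Divide $Q$ into $m^2$ cells $q$ of side $m$, and let $s_q$ be the slopes of the patterns on them. Apply (1) to each $q$, and sum over a $1/m$-net of values of each $s_q$. The patterns with $m^{-2}\sum_q|s_q-\rho|^2\ge m^{-1/2}$ contribute at most
\[
\exp\bigl(\ell^2[F(b)-2c_1m^{-1/2}+Cm^{-1}\log m]\bigr)
\]
to $Z_\ell(b)$. By Lemma~\ref{l:cell}, this is less than half of $Z_\ell(b)$.

For the other patterns, apply Lemma~\ref{l:moll} with $\lambda=m^{3/2}$, and then Lemma~\ref{l:osc}, to $h(x)-\rho\cdot x$. Its oscillation on $Q$ is at most $Cm^{-1/8}\ell$. In particular $b\cdot s(\eta)=b\cdot\rho+O(m^{-1/8})$. Since $F(b)-b\cdot\rho=-\sigma(\rho)$, the claim follows.
\end{proof}

\subsection{Approximate minimality}

Let $1/r\le\beta\le1$. We call $B(x,r)$ \emph{$\beta$-regular} in either of two cases.
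\begin{itemize}
\item \emph{Interior case.} The ball $B(x,2r)$ lies in $H$ and avoids $\Gamma$, and its weights are within a factor $e^{\pm\beta}$ of $\nu$. We put $\UU=\RR^2$.
\item \emph{Boundary case.} We have $x\cdot\nn=0$. In $B(x,2r)$, the path $\Gamma$ lies in the strip $|y\cdot\nn|\le\beta r$, the region $H$ lies above $\Gamma$, and the weights above the strip are within a factor $e^{\pm\beta}$ of $\nu$. We put $\UU=\{y:y\cdot\nn>0\}$.
\end{itemize}
Oscillations over the faces of $H$ in the ball and over $B(x,r)\cap\UU$ differ by $O(\beta r)$. This is smaller than the other errors below, and we do not distinguish them. Write $B_t=B(0,t)$.

\begin{definition}\label{d:stable}
A Lipschitz function $u$ on $B_1\cap\UU$ is \emph{$\eta$-stable} if the following holds. Let $D\subset B_1$ be a disc centred in $\overline\UU$, and let $v$ be a polynomial of degree at most two with $\nabla v\in U$ on $B_1$. Suppose that $\pm(u-v)\le0$ on $\partial D\cap\UU$ for one choice of sign, and put $\psi=(\pm(u-v))_+\mathbf 1_D$. Then there is a smooth $\tilde\psi$ on $\UU$ with $|\tilde\psi-\psi|\le\eta$ and
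\begin{equation}\label{e:stable}
c_1\int_\UU|\nabla\tilde\psi|^2\ \pm\int_\UU\nabla\sigma(\nabla v)\cdot\nabla\psi\le\eta .
\end{equation}
We call $h$ \emph{$\eta$-stable on $B(x,r)$} if $y\mapsto h(x+ry)/r$ is $\eta$-stable.
\end{definition}

\begin{proposition}\label{p:stable}
Let $B(x,r)$ be $\beta$-regular, with $r\ge C$, and let $h$ be Gibbs in this ball. Given any heights outside the ball, $h$ is $C\beta^\gamma$-stable on it with probability at least $1-e^{-r}$.
\end{proposition}

\begin{proof}
We may take $x=0$ and $\beta$ small. We work in unscaled variables, so $|D^2v|\le C/r$.

\emph{Step 1: Reductions.} Integration by parts shows that changing $\psi$ by $O(\beta r)$ in the supremum norm changes the second integral in \eqref{e:stable} by $O(\beta r^2)$. So the conclusion is unaffected by such changes. It therefore suffices to treat a net of polynomially many pairs $(D,v)$, and to bound the probability of failure for each pair by $e^{-2r}$.

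The two signs are symmetric, and we treat the upper one. After raising $v$ by $C\beta r$, we may assume that $h\le[v]$ on the faces outside $D$ that are adjacent to $D$. Condition on the heights outside $D$. Let $w$ denote the weight of the edges incident to faces in $D$.

Put $\ell=\lceil\beta^{-1/4}\rceil^2$. Call a cell of side $\ell$ \emph{good} if a large fixed neighbourhood of it lies in $D$ and, in the boundary case, above the strip. The rest of $D\cap H$ has area $O(\ell r+\beta r^2)=O(\beta^{1/2}r^2)$. On a good cell put $\rho_Q=\langle\nabla v\rangle_Q$ and $b_Q=\nabla\sigma(\rho_Q)$. Since $\ell^2\le Cr$, the function $v$ is within $O(1)$ of an affine function of slope $\rho_Q$ on $Q$. Put $\Sigma=\sum_Q\ell^2\sigma(\rho_Q)$, where all sums are over good cells.

\emph{Step 2: Competitors.} On each good cell take a pattern from Lemma~\ref{l:ld}(2). Normalize its height function $h_Q$ so that $|h_Q-v|\le C\ell^{1-\gamma}$, and replace it by
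\[
\bigl(h_Q\wedge[v+c_0d]\bigr)\vee[v-c_0d].
\]
Here $d$ is the distance to the complement of $Q$ shrunk by a constant. The new function equals $[v]$ near $\partial Q$, and it differs from $h_Q$ on $O(\ell^{2-\gamma})$ faces. So the change in weight, and the number of patterns with the same image, are at most $e^{C\ell^{2-\gamma}}$.

Use $[v]$ outside the good cells. We obtain a family $\cA'$ of height functions that equal $[v]$ outside $D$, lie within $C\ell^{1-\gamma}$ of $v$, and satisfy
\begin{equation}\label{e:low}
w(\cA')\ge\exp(-\Sigma-C\beta^\gamma r^2).
\end{equation}

\emph{Step 3: Comparison.} Let $\cA$ be the set of height functions, with the given values outside $D$, for which
\begin{equation}\label{e:bad}
\sum_Q\ell^2\Bigl[b_Q\cdot\langle\nabla\psi\rangle_Q+2c_1|\langle\nabla\psi\rangle_Q|^2\Bigr]\ge t .
\end{equation}
Consider height functions on the faces in $D$ or adjacent to $D$. By \eqref{e:h}, $\log w$ is an affine function of the heights, so Lemma~\ref{l:four} applies. The functions in $\cA\wedge\cA'$ have the given boundary values. Hence
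\[
\PP(\cA)\le w(\cA\vee\cA')/w(\cA').
\]
A function $h\vee h'\in\cA\vee\cA'$ has boundary values $[v]$, and it is within $C\ell^{1-\gamma}$ of $v+\psi$ on the good cells. Its slope on $Q$ is thus $\rho_Q+\langle\nabla\psi\rangle_Q+O(\ell^{-\gamma})$.

Apply Lemma~\ref{l:ld}(1) to each good cell and sum over a $1/\ell$-net of slopes. The edges outside the good cells and the difference between the weights and $\nu$ contribute a factor of at most $e^{C\beta^{1/2}r^2}$. This gives
\[
w(\cA\vee\cA')\le\exp(-\Sigma-t+C\beta^\gamma r^2).
\]
With \eqref{e:low} we get $\PP(\cA)\le\exp(-t+C\beta^\gamma r^2)$. For $t=(C+2)\beta^\gamma r^2$ this is at most $e^{-2r}$.

\emph{Step 4: Smoothing.} The first term of the sum in \eqref{e:bad} equals $\int_\UU\nabla\sigma(\nabla v)\cdot\nabla\psi+O(\beta^{1/2}r^2)$. Extend $\psi$ by reflection in the boundary case, and mollify it at scale $\lambda=\beta^{1/4}r$. Then $\ell/\lambda\le C\beta^{1/4}$. By Lemma~\ref{l:moll}, the result $\tilde\psi$ satisfies $|\tilde\psi-\psi|\le C\beta^{1/4}r$ and
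\[
\int_\UU|\nabla\tilde\psi|^2\le2\sum_Q\ell^2|\langle\nabla\psi\rangle_Q|^2+C\beta^{1/4}r^2 .
\]
Outside $\cA$, this gives \eqref{e:stable} after rescaling.
\end{proof}

\section{Local Law}\label{s:ll}

\subsection{Improvement of flatness}

This subsection is deterministic. The functions $u$ have the same Lipschitz bound as height functions.

\begin{lemma}[Comparison]\label{l:comp}
Let $u$ be $\eta$-stable with $\eta\le1$, and let $D,v$ be as in Definition~\ref{d:stable}. Suppose that $\operatorname{div}\nabla\sigma(\nabla v)\le0$ in $D\cap\UU$, that $\nn\cdot\nabla\sigma(\nabla v)\le0$ on $D\cap\partial\UU$, and that $u\le v$ on $\partial D\cap\UU$. Then $u\le v+C\eta^{1/4}$ in $D\cap\UU$. The symmetric lower bound also holds.
\end{lemma}

\begin{proof}
Integration by parts shows that the second integral in \eqref{e:stable} is nonnegative. So $\int|\nabla\tilde\psi|^2\le C\eta$. Apply Lemma~\ref{l:osc} on $B_2\cap\UU$, and note that $\psi$ vanishes outside $B_1$.
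\end{proof}

\begin{proposition}\label{p:improve}
There are $\theta\in(0,\frac1{10})$ and $\eps_0>0$ with the following property. Let $\eps\le\eps_0$ and $\rho\in\frac12U$. Let $u$ be $\eps^{10}$-stable and $\eps$-flat with slope $\rho$ on $B_1$.
\begin{enumerate}
\item In the boundary case, $|\nn\cdot\nabla\sigma(\rho)|\le C\eps$.
\item There is $\rho'$ with $|\rho'-\rho|\le C\eps$ such that $u$ is $\frac\eps4$-flat with slope $\rho'$ on $B_{2\theta}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Normalize so that $|u-\rho\cdot x|\le\eps$. Use \eqref{e:stable} with $D=B_1$ and $v=\rho\cdot x+\eps(4|x|^2-3)$. Then $\psi\le4\eps$ everywhere, and $\psi=u-v\ge\eps$ on $B_{1/2}\cap\UU$. Integration by parts gives
\[
c_1\int_\UU|\nabla\tilde\psi|^2-\nn\cdot\nabla\sigma(\rho)\int_{\partial\UU}\psi\le C\eps^2 ,
\]
where the boundary term is absent in the interior case. Hence $\nn\cdot\nabla\sigma(\rho)\ge-C\eps$, and the other sign gives the opposite bound. This proves (1). It follows that $\int|\nabla\tilde\psi|^2\le C\eps^2$.

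We prove (2) by contradiction, for a $\theta$ chosen at the end. Take counterexamples $u_k$ with $\eps_k\to0$ and slopes $\rho_k$ converging to some $\rho$. In the boundary case, use (1) to move $\rho_k$ by $O(\eps_k)$ to a Neumann slope. Put $w_k=(u_k-\rho_k\cdot x)/\eps_k$. Then $|w_k|\le C$. On $B_{1/2}\cap\UU$, the function $w_k$ is within $o(1)$ of a smooth $\tilde w_k$ whose Dirichlet energy is at most $C$.

\emph{Compactness.} Let $x\in B_{1/4}\cap\overline\UU$ and let $\delta$ be small. The set $\partial B(x,t)\cap\UU$ is connected. The squared oscillation of $\tilde w_k$ on it is at most $2\pi t$ times the integral of $|\nabla\tilde w_k|^2$ over it. Integrating against $dt/t$, we find $t\in(\delta,\sqrt\delta)$ for which this oscillation is at most $C|\log\delta|^{-1/2}$. This is the Courant--Lebesgue argument.

Affine functions of slope $\rho_k$ satisfy both versions of Lemma~\ref{l:comp}, and the error there is $O(\eps_k^{5/2})$. So the oscillation of $w_k$ on $B(x,\delta)\cap\UU$ is at most $C|\log\delta|^{-1/2}+o(1)$. A subsequence therefore converges uniformly on $B_{1/4}\cap\overline\UU$ to a continuous function $w$.

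\emph{The limit equation.} Put $A=D^2\sigma(\rho)$. Suppose that $w-\varphi$ has a strict local maximum at $x$, where $\varphi$ is quadratic and $\operatorname{tr}(AD^2\varphi)<0$. If $x\in\partial\UU$, suppose also that $\nn\cdot A\nabla\varphi(x)<0$. For large $k$ and a suitable constant, $v=\rho_k\cdot y+\eps_k(\varphi(y)+\text{const})$ satisfies the hypotheses of Lemma~\ref{l:comp} on a small disc around $x$, while $u_k(x)-v(x)$ is at least a fixed positive multiple of $\eps_k$. This is impossible. The same holds for minima.

Change variables linearly so that $A$ is the identity. In the interior case, $w$ is then a viscosity solution of $\Delta w=0$. In the boundary case, so is its even reflection. To see this, replace a test function at a point of $\partial\UU$ by its even part, and subtract a small multiple of the normal coordinate. This produces a nearby maximum of the type just excluded.

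Continuous viscosity solutions of $\Delta w=0$ are harmonic \cite{CC}. Hence $|\nabla w(0)|\le C$, and the oscillation of $w-\nabla w(0)\cdot x$ on $B_{2\theta}\cap\UU$ is at most $C\theta^2$. The constant does not depend on $\theta$. Choose $\theta$ so that $C\theta^2\le\theta/4$. Then $\rho'=\rho_k+\eps_k\nabla w(0)$ satisfies (2) for large $k$, a contradiction.
\end{proof}

\begin{corollary}\label{c:chain}
Let $r_j=\theta^jr_0$ and $|x_{j+1}-x_j|\le r_{j+1}$ for $0\le j<J$. Suppose that the balls $B(x_j,r_j)$ are all of interior type or all of boundary type. Suppose that $h$ is $\eta_j$-stable on $B(x_j,r_j)$ for $j<J$, and $\eps$-flat with slope $\rho\in\frac14U$ on $B(x_0,r_0)$. If
\[
\delta=\eps+\sum_{j<J}\eta_j^{1/10}\le c,
\]
then $h$ is $C\delta$-flat with slope $\rho$ on $B(x_j,r_j)$ for all $j\le J$.
\end{corollary}

\begin{proof}
Put $\eta_J=0$, $\delta_0=\max(\eps,\eta_0^{1/10})$ and $\delta_{j+1}=\max(\delta_j/2,\eta_{j+1}^{1/10})$. Then $\sum\delta_j\le2\delta$. We have $B(x_{j+1},r_{j+1})\subset B(x_j,2\theta r_j)$. By induction and Proposition~\ref{p:improve}, $h$ is $\delta_j$-flat on the $j$th ball with a slope $\rho_j$ satisfying $|\rho_j-\rho|\le C\sum_{i<j}\delta_i$. In particular $\rho_j$ stays in $\frac12U$.
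\end{proof}

\subsection{The local law at the boundary}

\begin{proposition}\label{p:law}
Suppose Assumption~\ref{a:dom} holds with $\rho\in\frac14U$. Then $\rho$ is Neumann, and for every $R\ge C$,
\[
\limsup_{N\to\infty}\PP_N\bigl(h\text{ is not $CR^{-\gamma}$-flat with slope $\rho$ on }B_R\bigr)\le Ce^{-R}.
\]
\end{proposition}

\begin{proof}
For $C\le r\le cN$, the ball $B_r$ is $\beta$-regular with $\beta=C(r^{-1}+(r/N)^\alpha)$. Consider the radii $R\theta^{-i}\le\delta N$, $i\ge0$. By Proposition~\ref{p:stable}, $h$ is stable on all these balls outside an event of probability $Ce^{-R}$. The tenth roots of the stability errors sum to at most $C(R^{-\gamma}+\delta^\gamma)$.

If $h$ is $\eps$-flat on $B_{\delta N}$, it is $\eps/\theta$-flat on the largest of the balls. Corollary~\ref{c:chain} then shows that it is $C(\eps+R^{-\gamma}+\delta^\gamma)$-flat on $B_R$. Also, Proposition~\ref{p:improve}(1) on the largest ball gives $|\nn\cdot\nabla\sigma(\rho)|\le C(\eps+\delta^\gamma)$ for large $N$. Let $N\to\infty$, then $\delta\to0$, then $\eps\to0$.
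\end{proof}

Let $H$ be a free half-plane and $\mu\in\GG_H(\rho)$ with $\rho\in\frac14U$. The constant sequence $(H,\mu)$ satisfies Assumption~\ref{a:dom}. So $\rho$ is Neumann, and uniformly in $H$, $\rho$ and $\mu$,
\begin{equation}\label{e:unif}
\mu\bigl(h\text{ is not $CR^{-\gamma}$-flat with slope $\rho$ on }B_R\bigr)\le Ce^{-R},\qquad R\ge C .
\end{equation}

\section{Infinite Paths}\label{s:paths}

Let $H$ be a free half-plane, and let $\rho=\rho(s)$ and $\rho'=\rho(s')$ lie in $\frac14U$, with $s<s'$. Sample independent covers $M\sim\mu\in\GG_H(\rho)$ and $M'\sim\mu'\in\GG_H(\rho')$, with heights $h,h'$. Put $g=h'-h$, normalized by $g(f_0)=0$.

The components of the symmetric difference $M\triangle M'$ are disjoint simple paths and loops. A path can end only with a boundary edge $e_j$. The function $g$ changes by $\pm1$ across these components and is constant across all other edges. A component has \emph{level $k$} if $g$ equals $k$ along one of its sides and $k+1$ along the other. Once $k$ is fixed, a face is \emph{low} if $g\le k$ and \emph{high} otherwise. A \emph{cluster} is a connected component in the dual graph of $H$.

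\subsection{Swapping and local modification}

Let $W$ be a finite set of edges. Exchange $M$ and $M'$ on every finite component that meets $W$. This map is an involution. It preserves the product of the weights, and on each of countably many events it changes a fixed finite set of edges. By the Gibbs property it preserves the joint law $\PP$. Therefore, for every event $A$ depending on $W$,
\begin{equation}\label{e:swap}
|\mu(A)-\mu'(A)|\le\PP(\text{an infinite path meets }W).
\end{equation}
Taking $W=\{e_j\}$, we also get
\begin{equation}\label{e:flux}
p_j(\mu')-p_j(\mu)=\EE\bigl[(g(f_{j+1})-g(f_j))\,\mathbf 1_{\{e_j\text{ lies on an infinite path}\}}\bigr].
\end{equation}

We also use finite energy. Suppose that every configuration in an event $E$ can be modified inside a fixed ball of radius $r$ so that it lies in $E'$. Then $\PP(E')\ge c_r\PP(E)$, where $c_r>0$ does not depend on the ball or on $\mu,\mu'$. The modifications come from the next lemma.

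\begin{lemma}\label{l:trunc}
Let $r\ge C$. Suppose that on $B=B(x,r)$ both $h'$ and $h+k$ are within $c_0r/10$ of an affine function $L$ with slope in $U$. Choose any collection of clusters of the set $\{g>k\}\cap B$. Then $h'$ can be lowered on the chosen clusters, inside $B(x,0.9r)$ only and never below $h+k$, so that afterwards $g=k$ on their intersection with $B(x,r/2)$. Symmetrically, $h'$ can be raised on clusters of $\{g<k\}\cap B$.
\end{lemma}

\begin{proof}
Put $V=[L+c_0(|\cdot-x|-0.7r)]$ and $h''=h'\wedge((h+k)\vee V)$ on $B$. On $B(x,r/2)$ we have $V\le h+k$, so $h''=h'\wedge(h+k)$ there. Outside $B(x,0.9r)$ we have $V\ge h'$, so $h''=h'$. Also $h''=h'$ wherever $g\le k$.

Use $h''$ on the chosen clusters and $h'$ elsewhere. On any two adjacent faces the result agrees with $h''$ or with $h'$. So it is a height function.
\end{proof}

\subsection{Orientation of the infinite paths}

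\begin{proposition}\label{p:oneway}
Almost surely, every infinite path begins with a boundary edge $e_j$, and $g(f_{j+1})=g(f_j)+1$ at that edge. Consequently,
\begin{equation}\label{e:start}
p_j(\mu')-p_j(\mu)=\PP(\text{an infinite path begins at }e_j)\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $k$ and $m$. Let $E$ be the event that some path of level $k$ either is bi-infinite and meets $B_m$, or is infinite and begins in $B_m$ with the wrong sign. It suffices to show that $\PP(E)=0$, since \eqref{e:start} then follows from \eqref{e:flux}.

\emph{Step 1: Cuts.} A \emph{cut} is a dual path in $H$ that joins $\Gamma$ on the left of $B_m$ to $\Gamma$ on the right, separates $B_m$ from infinity, and visits first only low faces and then only high faces. It crosses exactly one edge of level $k$.

A bi-infinite path meeting $B_m$ would cross a cut at two different edges. An infinite path beginning in $B_m$ separates the two ends of the cut. If its level is $k$, it is crossed exactly once, so its left side is low. Hence no cut exists on $E$.

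\emph{Step 2: Locating the level line.} Put $a=\rho'-\rho$ and $a_1=a\cdot\ttt>0$. Fix $\delta>0$, small in terms of $a$ and $\theta$, and a large $r_*$. We will let $R\to\infty$.

Put $K=2|a|/a_1$. Let $\pi$ be a dual path in $H$ from $\Gamma$ to $\Gamma$ that follows, within bounded distance, the left, top and right sides of the rectangle $\{|x\cdot\ttt|\le KR,\ x\cdot\nn\le R\}$. Let $T$ be the line $x\cdot\nn=R$, and let $x_0\in T$ satisfy $a\cdot x_0=0$. Put $r_j=\theta^jR/10$, and let $J$ be the last index with $r_J\ge r_*$.

We choose centres $x_j\in T$ by a Newton iteration. Given $x_j$, put $z_j=x_j+3r_{j+1}\nn$, and define $x_{j+1}\in T$ by
\[
g(z_j)+a\cdot(x_{j+1}-z_j)=k .
\]
Here $g(z_j)$ is the value on the face containing $z_j$. The points $z_0,\dots,z_{j-1}$ are at distance at least $3r_j$ from $T$. So for each $x$, \emph{the event $\{x_j=x\}$ depends only on the heights outside $B(x,r_j)$}.

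Proposition~\ref{p:stable} therefore applies to these random balls. Outside an event of probability $Ce^{-r_*}$, both $h$ and $h'$ are $Cr_j^{-\gamma}$-stable on $B(x_j,r_j)$ for all $j<J$. By \eqref{e:unif}, with probability tending to $1$ both are $o(1)$-flat on $B_{3KR}$, with slopes $\rho$ and $\rho'$. Let $\Omega$ be the intersection of these two events.

We claim that on $\Omega$, if $r_*$ and $R$ are large, then for all $j\le J$
\begin{equation}\label{e:ind}
\begin{gathered}
h,\ h'\text{ are $\delta$-flat on $B(x_j,r_j)$ with slopes }\rho,\ \rho',\\
|g(x_j)-k|\le3\delta r_j/\theta,\qquad |x_j-x_{j-1}|\le r_j/100\quad(j\ge1).
\end{gathered}
\end{equation}
For $j=0$ this follows from flatness on $B_{3KR}$. Suppose it holds up to $j$. Then $g(x)-g(z_j)-a\cdot(x-z_j)$ is at most $3\delta r_j$ in absolute value on $B(x_j,r_j)$. Taking $x=x_j$ gives $a_1|x_{j+1}-x_j|\le6\delta r_j/\theta$, which is at most $a_1r_{j+1}/100$ because $\delta$ is small. Taking $x=x_{j+1}$ gives $|g(x_{j+1})-k|\le3\delta r_j$. Flatness on the new ball follows from Corollary~\ref{c:chain}, applied to the whole chain of balls. This proves \eqref{e:ind}.

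For $x\in T$ with $r_{j+1}/8\le|x-x_j|\le r_j$, it follows that $g(x)-k$ has the sign of $(x-x_j)\cdot\ttt$ and has absolute value at least $a_1r_{j+1}/16$. These ranges overlap as $j$ varies. Outside $B(x_0,r_0/2)$, the sign of $g-k$ along $\pi$ is given by flatness on $B_{3KR}$. So on $\Omega$ we can split $\pi$ into consecutive pieces $\pi_-,\pi_0,\pi_+$ such that $\pi_-$ is low, $\pi_+$ is high, and $\pi_0\subset B(x_J,r_J/3)$.

\emph{Step 3: Creating a cut.} Work on $\Omega$, and put $B=B(x_J,r_J)$. By \eqref{e:ind} and the bound $|a|\le c_0/1000$, Lemma~\ref{l:trunc} applies in $B$. Let $\cK$ be the cluster of high faces in $B$ that contains the first face of $\pi_+$. Lower $h'$ on all the other clusters of high faces in $B$.

Afterwards $\pi_-$ is still low. The piece $\pi_+$ is still high, since its part in $B(x_J,0.9r_J)$ lies in $\cK$. Every face of $\pi_0$ is low or lies in $\cK$. Follow $\pi$ until it first enters $\cK$, move inside $\cK$ to the first face of $\pi_+$, and then follow $\pi_+$. This is a cut.

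\emph{Step 4: Conclusion.} Let $A$ be an event that depends on finitely many edges. For large $R$, the event $A\cap\{x_J=x\}$ depends only on the heights outside $B(x,r_J)$, and $r_J\le r_*/\theta$. Apply finite energy for each $x$ and sum. This gives $c_*\in(0,1)$, depending on $r_*$ but not on $A$, such that
\[
\PP(A\cap\{\text{a cut exists}\})\ge c_*\bigl(\PP(A)-Ce^{-r_*}\bigr).
\]
Choose $A$ to approximate $E$. In the limit, $\PP(E\cap\{\text{a cut exists}\})\ge c_*(\PP(E)-Ce^{-r_*})$. The left side is zero by Step 1. So $\PP(E)\le Ce^{-r_*}$ for every large $r_*$.
\end{proof}

\subsection{From the boundary to the interior}

\begin{proposition}\label{p:tv}
Let $W$ be a finite set of edges, and let $R$ be large in terms of $W$. Let $I_R$ be a finite interval of indices such that $f_j,f_{j+1}\notin B_{2R}$ for $j\notin I_R$. For every event $A$ depending on $W$,
\[
|\mu(A)-\mu'(A)|\le Ce^{-R}+C_R\sum_{j\in I_R}\bigl(p_j(\mu')-p_j(\mu)\bigr).
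\]
The constants do not depend on $s,s',\mu,\mu'$.
\end{proposition}

\begin{proof}
By \eqref{e:unif}, outside an event of probability $Ce^{-R}$ both height functions are $CR^{-\gamma}$-flat on $B_R$. Suppose that this holds and that an infinite path $\pp$, of level $k$, meets $W$. We will modify $h'$ inside $B_R$ so that an infinite path begins at some $e_j$ with $j\in I_R$. The proposition then follows from finite energy, \eqref{e:swap} and \eqref{e:start}.

If $\pp$ already begins in $I_R$, there is nothing to do. By Proposition~\ref{p:oneway} and symmetry, we may assume that it begins to the right of $I_R$. It divides the faces of $H$ into a left part $\mathcal L$ and a right part $\mathcal R$. The faces along its left side are low, and those along its right side are high. All faces of $\mathcal R$ on $\Gamma$ lie to the right of $I_R$.

The function $g$ takes the value $k$ near $W$. So on $B_R$ the functions $h'$, $h+k$ and $h+k+1$ are within $c_0R/100$ of one affine function. Apply Lemma~\ref{l:trunc} twice.
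\begin{enumerate}
\item In $B_R$, lower $h'$ on the high clusters contained in $\mathcal L$. All faces of $\mathcal L\cap B_{R/2}$ become low, and nothing changes in $\mathcal R$.
\item In $B_{R/4}$, raise $h'$ towards $h+k+1$ on all low clusters. All faces in $B_{R/8}$ become high.
\end{enumerate}
Let $\cK$ be the cluster of high faces that now contains $f_0$. Since $R$ is large, a dual path inside $B_{R/8}$ joins $f_0$ to the right side of $\pp$. That side is still high, so $\cK$ is infinite.

A face of $\mathcal L\setminus B_{R/4}$ that is now high lies outside $B_{R/2}$ and was high originally. So it is adjacent neither to $B_{R/4}$ nor to $\mathcal R$. Hence $\cK\subset\mathcal R\cup B_{R/4}$, and the leftmost face $f_i$ of $\Gamma$ in $\cK$ lies in $B_{R/4}$.

The face $f_{i-1}$ is low, so a path of level $k$ begins at $e_{i-1}$, and its high side lies in $\cK$. Suppose that this path is finite. By the choice of $i$, its other end is to the right. Then the path and a segment of $\Gamma$ enclose $\cK$, which is impossible. So the path is infinite.
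\end{proof}

\section{Gibbs Measures and Local Statistics}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Take $\rho_*=\rho$. By Proposition~\ref{p:law}, $\rho$ is Neumann. Conditions (1) and (2) of Assumption~\ref{a:dom} show that the pairs $(H_N,\PP_N)$ are locally precompact, and that every limit of $H_N$ is a free half-plane. The Gibbs property is local, so it passes to the limit. So does the estimate in Proposition~\ref{p:law}, which shows that the limit has slope $\rho$. The last assertion follows from Theorem~\ref{t:class}(4), whose proof below uses only the part just proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
(1) Necessity was noted before \eqref{e:unif}. Conversely, let $\rho=\rho_*$ be Neumann. Let $\PP_N$ be the Gibbs law in $B_N$ with the values $[\rho\cdot x]$ outside. Apply Proposition~\ref{p:stable}, and then Lemma~\ref{l:comp} with affine functions of slope $\rho$. With probability tending to $1$, $h$ is $CN^{-\gamma}$-flat on $B_N$. So Assumption~\ref{a:dom} holds, and any subsequential limit lies in $\GG_H(\rho)$.

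(2) For nearby slopes this is \eqref{e:start}. In general, cover $[s,s']$ by finitely many small intervals, and use (1) to choose measures at intermediate slopes.

(3) Work in one component of $S$. Let $p_j^-(s)$ be the supremum of $p_j(\mu)$ over all measures with parameter less than $s$. Let $p_j^+(s)$ be the infimum over all measures with parameter greater than $s$. By (2),
\[
d_j(s):=p_j^+(s)-p_j^-(s)\ge0,
\]
and the intervals $(p_j^-(s),p_j^+(s))$ are disjoint for distinct $s$. So, outside a countable set of $s$, we have $d_j(s)=0$ for all $j$.

Fix such an $s$ and take $\rho_*=\rho(s)$. Choose $s_n\downarrow s$ and $\mu_n\in\GG_H(\rho(s_n))$. By (2), $p_j(\mu_n)\to p_j^+(s)$. Every $\mu\in\GG_H(\rho(s))$ has $p_j^-(s)\le p_j(\mu)\le p_j^+(s)$, so $p_j(\mu_n)-p_j(\mu)\to0$ for each $j$. In Proposition~\ref{p:tv}, let $n\to\infty$ and then $R\to\infty$. We find that $\mu_n\to\mu$ locally. The sequence $\mu_n$ does not depend on $\mu$, so $\mu$ is unique.

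(4) Let $s_-<s<s_+$ and $\mu_\pm\in\GG_H(\rho(s_\pm))$. Heights are Lipschitz, so bounded convergence gives
\[
\sum_{j=0}^{m-1}d_j(s)\le\bigl(\EE_{\mu_+}-\EE_{\mu_-}\bigr)\bigl[h(f_m)-h(f_0)\bigr]\le C|\rho(s_+)-\rho(s_-)|\,m+o(m).
\]
Letting $m\to\infty$ and then $s_\pm\to s$, we obtain, for every $H$ and every $s\in S$,
\begin{equation}\label{e:dens}
\lim_{m\to\infty}\frac1m\sum_{j=0}^{m-1}d_j(s)=0 .
\end{equation}
A symmetry of $H$ maps each set $\GG_H(\rho)$ to itself. So for periodic $H$ the sequence $d_j(s)$ is periodic in $j$, and \eqref{e:dens} forces it to vanish. The argument in (3) then gives uniqueness.

(5) By \eqref{e:unif}, the set of pairs $(H,\mu)$ with $\mu\in\GG_H(\rho)$ is compact in the local topology. So the maximum and minimum of $p_j$ over $\GG_H(\rho)$ are Borel functions of $H$, and so is their monotone limit $d_j(s)$. The sequence $d_j(s)$ is stationary and takes values in $[0,1]$. Taking expectations in \eqref{e:dens} gives $d_j(s)=0$ almost surely for all $j$.
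\end{proof}

\section{Explicit Examples}\label{s:ex}

\begin{example}[Dominoes and lozenges]\normalfont
Take the square or hexagonal lattice with uniform weights, and identify its lattice of colour-preserving translations with $\ZZ^2$. The Newton polygon has no interior lattice point, so every interior slope is liquid.

For the square lattice with monomers of weight $z>0$ on a horizontal line, we obtain the model of \cite{GJL,BLQ}. There is exactly one Gibbs measure for each Neumann slope, and it is the local limit at every liquid boundary point of that slope in every domain. The same holds for lozenge tilings with a free side, and for periodic cuts of either lattice in any rational direction.

Now let $\Gamma$ be the sequence of faces crossed by a line of irrational direction. This sequence is generated by the return map of a linear flow on the torus, which preserves transverse Lebesgue measure. By Theorem~\ref{t:class}(5), for each Neumann slope the Gibbs measure is unique for almost every position of the line.
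\end{example}

\begin{example}[Doubly free-boundary rail-yard dimers]\normalfont
Consider the measure of \cite[Section 2]{Li}, in the notation of that paper. A state has weight
\[
u^{|\lambda^{(l)}|}\,v^{|\lambda^{(r+1)}|}\prod_{i=l}^rx_i^{d_i},
\]
where $d_i$ counts the diagonal dimers in column $i$, and the $x_i$ are piecewise periodic $q$-volume weights with mesh $\epsilon$. Assume that the periodic word of the first block continues to column $l$, and that $\epsilon l=V_0+O(\epsilon)$.

Across column $i$, the size of the partition changes by $b_id_i$, where $b_i=\pm1$ is the sign of the column. So the weight equals
\[
(uv)^{|\lambda^{(r+1)}|}\prod_{i=l}^r(u^{-b_i}x_i)^{d_i}.
\]
Local changes near the left boundary do not affect the first factor. There the measure is therefore Gibbs, with monomer weight $1$ and diagonal weights $u^{-b_i}x_i$.

Let $G$ be the periodic rail-yard graph of the first block. Give its diagonals the weights $u^{-1}e^{-V_0}\tau_k$ in the plus columns and $ue^{V_0}\tau_k^{-1}$ in the minus columns. Assumption~\ref{a:G} holds. Indeed, we may match all even vertices horizontally to the left, or all to the right. In one of these two matchings we may then replace the dimers of any given column by its diagonals.

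Let $\Gamma$ be the column of faces just to the left of the boundary vertices, and split each monomer weight equally among the boundary edges at that vertex. Conditions (1) and (2) of Assumption~\ref{a:dom} hold with $\alpha=1$ and $N$ a small multiple of $1/\epsilon$. The limiting half-plane is periodic.

Consequently, at every point of the left boundary where the rescaled height has a differentiable limit with liquid slope, the local statistics converge to the unique Gibbs measure of that slope. The parameter $v$, the other blocks and the second free boundary affect this limit only through the tangential slope. The right boundary is treated in the same way.
\end{example}

\appendix

\section{Technical Results}\label{s:app}

\begin{lemma}[Four functions theorem \cite{AD}]\label{l:four}
Let $w\ge0$ be a function on a finite distributive lattice such that $w(x)w(y)\le w(x\wedge y)w(x\vee y)$. For subsets $\cA,\cA'$, let $\cA\wedge\cA'$ and $\cA\vee\cA'$ be the sets of pairwise minima and maxima. Then
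\[
w(\cA)\,w(\cA')\le w(\cA\wedge\cA')\,w(\cA\vee\cA').
\]
\end{lemma}

\begin{lemma}\label{l:poly}
For small $\gamma>0$, the mean of $|P(e^{b_1}z,e^{b_2}w)|^{-\gamma}$ over the unit torus is bounded, locally uniformly in $b$.
\end{lemma}

\begin{proof}
Let $p$ be a polynomial in one variable of degree at most $d$, and let $\|p\|$ be the largest modulus of its coefficients. For $|z|=1$ and any $\zeta$, we have $|z-\zeta|\ge c\max(1,|\zeta|)\,|z-\zeta'|$, where $\zeta'$ is a point of the unit circle nearest to $\zeta$. Factor $p$ and apply H\"older's inequality. For $\gamma<1/d$, the mean of $|p|^{-\gamma}$ over the circle is at most $C\|p\|^{-\gamma}$. Apply this bound in $w$, and then in $z$ to one nonzero coefficient.
\end{proof}

\begin{lemma}\label{l:moll}
Let $\varphi$ be $C$-Lipschitz on $\RR^2$, and let $\varphi_\lambda$ be its convolution with a standard mollifier supported in $B_\lambda$. Let $\mathcal Q$ be a finite family of cells of side $\ell\le\lambda$. For a bounded set $E$, let $E'$ be its part within distance $\lambda$ of the complement of these cells. Then $|\varphi_\lambda-\varphi|\le C\lambda$ and
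\[
\int_E|\nabla\varphi_\lambda|^2\le2\sum_{Q\in\mathcal Q}\ell^2|\langle\nabla\varphi\rangle_Q|^2+C(\ell/\lambda)^2|E|+C|E'| .
\]
\end{lemma}

\begin{proof}
On $E'$ use the Lipschitz bound. On $E\setminus E'$, replace the mollifier by its average on each cell. This shows that $\nabla\varphi_\lambda$ differs by $O(\ell/\lambda)$ from the mollification of $\sum_Q\langle\nabla\varphi\rangle_Q\mathbf 1_Q$. Mollification does not increase the $L^2$ norm.
\end{proof}

\begin{lemma}\label{l:osc}
Let $\varphi$ be $C$-Lipschitz on a square, disc or half-disc of diameter $r$, and let $\eta\le1$. Suppose that $|\tilde\varphi-\varphi|\le C\eta r$ and $\int|\nabla\tilde\varphi|^2\le C\eta r^2$. Then the oscillation of $\varphi$ is at most $C\eta^{1/4}r$.
\end{lemma}

\begin{proof}
By the Poincar\'e inequality, $\int|\varphi-\bar\varphi|^2\le C\eta r^4$, where $\bar\varphi$ is the mean of $\varphi$. If $|\varphi-\bar\varphi|=t$ at some point, the Lipschitz bound shows that this integral is at least $ct^4$.
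\end{proof}

\end{document}
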